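\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Er}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathsf k}
\newcommand{\om}{\omega}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Projective Infinity and the Carter Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The rotating Kerr metrics admit a Killing tensor of valence two which cannot be
  built from the metric and its Killing fields. We prove that, near infinity, they
  are the only stationary, asymptotically flat vacuum metrics of non-zero mass with
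  this property. The same holds for conformal Killing tensors, so it is enough to
  have a quadratic constant of motion for light rays. We assume neither axial
  symmetry nor a horizon, and impose no condition on the algebraic type, the growth
  or the time dependence of the tensor.

  The proof starts from the extension of the Levi-Civita connection to a weighted
  b-tangent bundle at spatial infinity. This associates to any conformal Killing
  tensor a parallel tractor on the boundary. In the presence of mass, this tractor
  either gives rise to Killing fields that generate the tensor, or it forces all
  multipole moments to take their Kerr values.
\end{abstract}

\subjclass[2020]{primary: 83C57; secondary: 83C20, 83C30, 53B10, 70H07}
\keywords{Kerr metric, Carter constant, Killing tensor, projective infinity,
  multipole moments}
\maketitle

\section{Introduction}\label{1}
In 1968, B.\ Carter discovered a constant of motion for the geodesics of the Kerr
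metric which is not explained by its isometries \cite{Carter1}. It is quadratic in
the momenta and hence corresponds to a Killing tensor \cite{WP}. This constant makes
the geodesic flow integrable, and it underlies the usual description of orbits around
a rotating black hole and of its shadow. Near infinity, however, the Kerr metrics
form just two parameters in an infinite dimensional family of stationary,
asymptotically flat vacuum metrics, which are distinguished by their multipole
moments. It is natural to ask whether any other member of this family has a constant
of Carter's type. This question has received particular attention in connection with
observational tests of the Kerr geometry, see \cite{Brink,Will,MW,Markakis}.

For axisymmetric sources in Newtonian gravity, such a constant forces the mass
moments to follow the same pattern as those of Kerr, but it leaves the quadrupole
moment free \cite{Will,Markakis}. The resulting field is the one of Euler's problem
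of two fixed centers. S.\ Mirshekari and C.\ Will showed in \cite{MW} that its
relativistic analog loses the constant at the first post-Newtonian order. There are
further non-existence results for explicit metrics, as in \cite{KM}, and a
reducibility theorem in valence three for static, axisymmetric metrics
\cite{Vollmer}. The classical work on separability assumes commuting Killing fields
that preserve the tensor, or a special algebraic type, see \cite{Carter2,BF,HM}. The
characterization of Kerr in \cite{BV} uses a Killing spinor, whose existence is a much
stronger condition and already forces the Weyl tensor to be algebraically special. To
our knowledge, the question for general Killing tensors of valence two has remained
open.

The current article answers it. Let us call a conformal Killing tensor of valence two
\textit{reducible} if it is the sum of a function times the metric and of a linear
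combination, with constant coefficients, of symmetric products of Killing fields. A
\textit{stationary vacuum end} is a neighborhood of infinity in a stationary,
asymptotically flat vacuum space-time, see Definition \ref{def-end}.

\begin{thm*}
  Let $(M,g)$ be a stationary vacuum end of non-zero mass. Then one of the following
  holds near infinity.

  (1) The metric $g$ is isometric to a Kerr metric with non-zero angular momentum, and
  any conformal Killing tensor of valence two is reducible up to a constant multiple
  of the Carter tensor.

  (2) Any conformal Killing tensor of valence two is reducible.

  \noindent For Killing tensors, the function multiplying the metric is constant in
  both cases.
\end{thm*}

In (1) we allow all values of the Kerr parameters, since the statement only concerns
the end. We make no claim about ends of zero mass or about higher valence.

Our approach comes from the work of A.\ \v Cap and A.R.\ Gover on projectively
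pre-compact metrics \cite{CG}. They show that, for metrics with the asymptotics of a
massive space-time at spatial infinity, the Levi-Civita connection extends to a
weighted version of the b-tangent bundle, and that it restricts to the projective
tractor connection on the boundary. They use this to transport the metric itself to
the boundary. We apply the same idea to the prolongation of the conformal Killing
equation. This gives a complete asymptotic expansion for any solution, whose leading
term is a parallel tractor. For Killing fields, a related use of the prolonged system
and of the mass is due to R.\ Beig and P.\ Chru\'sciel \cite{BC}.

The article is organized as follows. Section \ref{2} establishes the expansion and
reduces the conformal Killing equation near infinity to ordinary differential
equations along the light rays of the Schwarzschild metric. In Section \ref{3}, we
first show that a stationary conformal Killing tensor starts as $q(L)+E\,c\cdot L$.
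Here $E$ is the energy, $L$ the angular momentum, $q$ a quadratic form and $c$ a
vector. The main step is Proposition \ref{prop-low}, which controls the quadrupole
moment. The obstruction found there is invisible in linearized gravity, and it is a
general version of the one in \cite{MW}. An induction over the higher moments then
shows that $g$ is a Kerr metric if $q$ has rank at least two, and that the tensor is
reducible otherwise. Finally, we exclude time dependent tensors.

\section{Conformal Killing tensors at spatial infinity}\label{2}
In this section, we describe the behavior of conformal Killing tensors towards the
boundary and derive the equations that govern their expansions.

\subsection{Setup and background}\label{2.1}
We work on $M=\R\times\{x\in\R^3:r>R\}$, where $r=|x|$, and increase $R$ whenever this
is convenient. Put $\rho=1/r$ and $\om=x/r\in S^2$. For $f=1-2m\rho$, the
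Schwarzschild metric is $g_m=-f\,dt^2+f^{-1}dr^2+r^2g_{S^2}$.

\begin{definition}\label{def-end}
  A \textit{stationary vacuum end} of mass $m\neq0$ is a Ricci flat Lorentzian metric
  $g$ on $M$ such that the Cartesian components of $\rho^{-2}(g-g_m)$ are independent
  of $t$ and real analytic in $(\rho,\om)$ up to $\rho=0$.
\end{definition}

We use two results of \cite{BS,Kundu}, see \cite{Dain} for the passage from the orbit
space to the space-time metric. First, any stationary vacuum metric of non-zero mass
which is asymptotically flat in the usual sense takes this form near infinity in
suitable coordinates. Second, two such metrics with the same multipole moments
\cite{Hansen} are isometric near infinity. The moments are computed from Taylor
expansions at infinity. Thus two ends whose difference vanishes to infinite order in
$\rho$ are isometric near infinity.

We view symmetric tensors as polynomials in the momenta $E=-p_t$ and $p\in\R^3$, and
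put $L=x\times p$. The metrics $g$ and $g_m$ have Hamiltonians $H=\frac12g^{-1}$ and
$H_m$, and $H_0$ is the one of Minkowski space. A quadratic polynomial $K$ is a
\textit{Killing tensor} if $\{K,H\}=0$ and a \textit{conformal Killing tensor} if
$\{K,H\}$ is divisible by $H$. The latter are always considered modulo multiples
$\lambda H$ with a function $\lambda$, so they may be taken to be trace-free. We call
an object \textit{stationary} if it is independent of $t$.

Let $\A^d$ be the space of polynomials whose Cartesian coefficients have an asymptotic
expansion into terms $r^j(\log r)^i\,a(t/r,\om)$ on $U=\{|t|<r\}$. Here $j\leq d$ is
an integer, $a$ is smooth, finitely many $i$ occur for each $j$, and the expansion can
be differentiated termwise. The sum of the terms with a given $j$ is the \textit{part
  of degree $j$}. We have $\{\A^d,\A^e\}\subset\A^{d+e-1}$. We write $+\A^d$ for an
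error in $\A^d$. Likewise, $O(\rho^j)$ stands for an expansion in which only powers
$\rho^{j'}$ with $j'\geq j$ occur, \textit{logarithmic factors being allowed}.

\subsection{Extension to the boundary}\label{2.2}
Using the coordinates $(\rho,t/r,\om)$, we attach the boundary $\rho=0$ to $U$ and
obtain a manifold $\overline U$. The boundary is three dimensional de Sitter space. The
fields $\rho^{-1}\partial_\mu$ form a frame for the b-tangent bundle $T^b\overline U$,
whose sections are the vector fields tangent to the boundary. So after trivializing
densities by the volume of $g$, the Cartesian fields $\partial_\mu$ form a frame for
the bundle $T^b\overline U(-1)$ of \cite{CG}. The Christoffel symbols of $g$ lie in
$\rho^2C^\infty(\overline U)$, while the Cartesian components of a vector field on
$\overline U$ lie in $\rho^{-2}C^\infty(\overline U)$. Hence the Levi-Civita connection
$\nabla$ extends smoothly to this bundle, and the $\partial_\mu$ are parallel along the
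boundary. This is the extension from Section 2 of \cite{CG}, where its restriction to
the boundary is identified with the standard tractor connection.

\begin{prop}\label{prop-ext}
  (1) Any trace-free conformal Killing tensor $K$ of valence two lies in $\A^4$, and
  $K=0$ if $K\in\A^{-1}$. If $K\neq0$ has leading part of degree $d$, then
  $\nabla^dK$ extends continuously to the boundary, with a non-zero parallel tractor
  as its boundary value.

  (2) Let $\zeta\in\A^1$ be a stationary vector field without logarithmic terms, for
  which $\{\zeta,H\}$ vanishes to infinite order in $\rho$. Then near infinity there
  is a stationary Killing field with the same expansion as $\zeta$.
\end{prop}
\begin{proof}
  (1) The conformal Killing equation is of finite type, and in the flat case its
  solutions are polynomials of degree at most four, see \cite{Eastwood,BCEG}.
  Differentiating it four times and commuting derivatives thus gives a universal
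  identity
  \[
    \nabla^5K=\textstyle\sum_{i=0}^3\nabla^i\mathrm{Rm}*\nabla^{3-i}K,
  \]
  where $\mathrm{Rm}$ is the curvature and $*$ denotes sums of contractions. We have
  $\nabla^i\mathrm{Rm}\in\rho^{3+i}C^\infty(\overline U)$. Put
  $s=(\rho^{4-j}\nabla^jK)_{j=0,\dots,4}$. For any section $\xi$ of $T^b\overline U$,
  we get $\nabla_\xi s=A(\xi)s$, with $A(\xi)$ smooth up to the boundary in the frame
  $\partial_\mu$. Since $\nabla$ extends, the components of $s$ in this frame satisfy
  a system
  \begin{equation}\label{fuchs}
    \rho\partial_\rho s=A(\rho,t/r,\om)s
  \end{equation}
  with smooth coefficients. For $\rho=0$, the matrix $A$ is triangular with diagonal
  entries $4,\dots,0$. By the Frobenius method, $s$ has an expansion in non-negative
  integer powers of $\rho$ and in powers of $\log\rho$, depending smoothly on the other
  variables. Thus $K\in\A^4$. By Gronwall's inequality, $s$ can vanish to infinite
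  order only if $s=0$.

  The leading part of a non-zero $K$ solves the flat equation, so it is a homogeneous
  polynomial of some degree $d\geq0$. Then the components of $\nabla^dK$ tend to
  constants, not all zero, and these define a parallel tractor.

  (2) Killing fields satisfy $\nabla^2\zeta=\mathrm{Rm}*\zeta$. So the expansion of
  $(\rho\zeta,\nabla\zeta)$ along $t=0$ is a formal power series solution of a system
  of the form \eqref{fuchs}, whose coefficients are analytic. Such a formal solution
  converges for small $\rho$, uniformly in $\om$ and smoothly in $\om$. For the
  resulting field, the bracket with $H$ is analytic in $\rho$ and has zero expansion,
  so it vanishes.
\end{proof}

\subsection{Multipoles and normal forms}\label{2.3}
From now on, all polynomials are stationary unless stated otherwise. We decompose them
into four parts $F^{\pm\pm}$. The first sign is the parity under $E\mapsto-E$, and the
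second one is the parity under the inversion $(x,p)\mapsto(-x,-p)$.

Let $\Ha_\ell$ be the space of spherical harmonics of degree $\ell$. For a function $Z$
on $S^2$, put $W_Z=L\cdot\nabla Z$, using the gradient on $S^2$. For $Y,Z\in\Ha_\ell$,
we define the \textit{multipole}
\begin{equation}\label{multipole}
  h_{Y,Z}=\rho^{\ell+1}(E^2+|p|^2)Y+\rho^{\ell+2}EW_Z\in\A^{-\ell-1}.
\end{equation}
Its two summands have parities $(+,(-1)^\ell)$ and $(-,(-1)^{\ell+1})$. The following
standard fact says that these are all linearized solutions.

\begin{lemma}\label{lem-mult}
  Let $\ell\geq1$. Any stationary solution of the linearized vacuum equation on
  Minkowski space over $r>0$, which is homogeneous of degree $-\ell-1$, has the form
  $h_{Y,Z}+\{\zeta,H_0\}$. Here $Y,Z\in\Ha_\ell$, and $\zeta$ is a stationary vector
  field with components homogeneous of degree $-\ell$.
\end{lemma}
\begin{proof}
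  Write the solution as a tensor $h_{\mu\nu}$. The equations say that $h_{tt}$ is
  harmonic, and that the curl of $h_{ti}$ is the gradient of a harmonic function. By
  homogeneity, subtracting a multipole makes both vanish. Then $h_{ti}$ is the gradient
  of a homogeneous function. Moreover, $h_{ij}$ has zero linearized Ricci tensor and
  hence, in dimension three, zero linearized curvature. So it is the symmetrized
  derivative of a vector field $\zeta$ on the simply connected set
  $\R^3\setminus\{0\}$. Now $(r\partial_r+\ell)\zeta$ is a Euclidean Killing field, and
  $r\partial_r+\ell$ is invertible on those, so we may take $\zeta$ to be homogeneous.
\end{proof}

The term $\{\zeta,H_0\}$ can be removed from the expansion of $H$ by moving the
coordinates by $\zeta$. This does not affect the parts of $H$ of degree greater than
$-\ell-1$, and it changes elements of $\A^2$ only by elements of $\A^{1-\ell}$.

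Let $H^J$ be the Hamiltonian of the Kerr metric with mass $m$ and angular momentum
$J\in\R^3$. We start from Boyer--Lindquist coordinates and pass to the Cartesian
coordinates for which they are oblate spheroidal. Then $H^J$ is invariant under
inversion and under rotations about $J$, the even part of $H^J-H_m$ lies in $\A^{-3}$,
and the odd part is $2\rho^3f^{-1}E\,J\cdot L+\A^{-4}$. The Carter constant has the
form $L^2+\A^0$. We write $\equiv$ for equality modulo multiples of $H_m$.

\begin{lemma}\label{lem-normal}
  There are $J\in\R^3$, $Y,Z\in\Ha_2$ and coordinates in which $\delta=H-H^J$ satisfies
  $\delta=h_{Y,Z}+\A^{-4}$ and
  \begin{equation}\label{quad}
    r^2\delta^{++}\equiv Y\big((2\rho+10m\rho^2)E^2-\tfrac12m\rho^4L^2\big)+\A^{-3}.
  \end{equation}
  In particular, $H=H_m+2\rho^3E\,J\cdot L+\A^{-3}$,
  $H^{-+}=2\rho^3f^{-1}E\,J\cdot L+\A^{-4}$ and $H^{+-}\in\A^{-4}$.
\end{lemma}
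\begin{proof}
  The leading part of the difference of two vacuum metrics solves the flat linearized
  equation. Apply Lemma \ref{lem-mult} with $\ell=1$ to $H-H_m$. Since $m\neq0$, the
  first summand of the multipole can be removed by a translation of $x$. The second one
  defines $J$. Applying the lemma with $\ell=2$ to $H-H^J$ gives the first claim.

  The static quadrupole solution of the vacuum equation linearized at $g_m$ is given by
  the first order terms of
  \[
    -f(1+2hY)dt^2+f^{-1}(1-2hY)dr^2+r^2(1+2(w-h)Y)g_{S^2},
  \]
  see \cite{RW,HT}. Here $h$ is a multiple of the Legendre function $Q_2^2(r/m-1)$ and
  $dw/dr=-2m\rho^2h/f$. We normalize by $h=\rho^3+3m\rho^4+O(\rho^5)$, so
  $w=\frac12m\rho^4+O(\rho^5)$. The change of the Hamiltonian is
  \[
    \delta_Y=Y\big(h(E^2/f+fp_r^2)+(h-w)\rho^2L^2\big)\equiv Y(2hE^2/f-w\rho^2L^2),
  \]
  which gives the right hand side of \eqref{quad}.

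  Since $H^J-H_m\in\A^{-2}$ and $\delta\in\A^{-3}$, the difference $\delta$ solves the
  equation linearized at $g_m$ up to terms of degree $-7$. This equation respects both
  parities. So $\delta^{++}-\delta_Y$ lies in $\A^{-4}$, and its part of degree $-4$
  solves the flat linearized equation. As multipoles with $\ell=3$ have no component of
  parity $(+,+)$, this part can be removed by a change of coordinates.
\end{proof}

We use these coordinates in what follows. Suppose that $F\in\A^d$ and $S\in\A^{d-1}$
satisfy $\{F,H\}=S+\Lambda H$. Then $\Lambda\in\A^{d-1}$, and
\begin{equation}\label{error}
  \{F,H_m\}\equiv S+\Er,\qquad \Er=\Lambda(H-H_m)-\{F,H-H_m\}\in\A^{d-3}.
\end{equation}
If $S\in\A^{d-2}$, then the leading part of $\Lambda$ is determined by the part $F_d$
of degree $d$ of $F$. In this case, the part of degree $d-3$ of $\Er$ is obtained from
$F_d$ by a linear map \textit{which reverses the first parity and preserves the second
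  one}. Indeed, the leading part of $H-H_m$ has parity $(-,+)$.

\subsection{Transport along Schwarzschild light rays}\label{2.4}
Put $F'=r^2\{F,H_m\}$ and $v=\rho'=-fp_r$. Then
\[
  v^2\equiv E^2-f\rho^2L^2,\qquad v'\equiv-\rho(1-3m\rho)L^2 .
\]
On functions on $T^*S^2$, the prime acts as the geodesic vector field
$D=\{\,\cdot\,,L^2/2\}$. Off the zero section, the flow of $D/|L|$ has period $2\pi$,
so such functions decompose into Fourier \textit{modes} $k\in\mathbb Z$. The operator
$\kk^2:=-D^2/L^2$ acts by $k^2$ on the mode $k$, and the inversion acts by $(-1)^k$.
Functions of $L$ have mode zero, and brackets with them preserve modes. For
$Y\in\Ha_\ell$, only modes with $|k|\leq\ell$ occur in $Y$ and in $W_Y$. For $\ell=2$,
the modes of $Y$ are $0$ and $\pm2$.

Modulo $H$, any quadratic polynomial has a unique representative without a term in
$p_r^2$, and passing to it preserves each $\A^d$. We always use this representative
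for unknown tensors, and write it as
\begin{equation}\label{F}
  F=\phi E^2+v\beta+\tau+E(\chi v+\xi).
\end{equation}
The coefficients are polynomials on $T^*S^2$ that depend on $\rho$. Here $\phi,\chi$
are functions on $S^2$, $\beta,\xi$ are linear and $\tau$ is quadratic. We have
$F\in\A^d$ if and only if $\phi,\chi=O(\rho^{-d})$, $\beta,\xi=O(\rho^{1-d})$ and
$\tau=O(\rho^{2-d})$. Define
\[
  Qy=\rho(1-3m\rho)y+f\rho^2y_\rho,\qquad \B y=\kk^2y-(Qy)_\rho ,
\]
where the subscript denotes a derivative. For $y$ independent of $\rho$, this gives
\begin{equation}\label{B}
  \B(\rho^jy)=(\kk^2-(j+1)^2)\rho^jy+(j+2)(2j+3)m\rho^{j+1}y.
\end{equation}

\begin{lemma}\label{lem-transport}
  Suppose that $F'\equiv E^2a+b+E(E^2\tilde a+\tilde b)+\A^{-n}$, where
  $a,b,\tilde a,\tilde b$ are polynomials on $T^*S^2$ depending on $\rho$. Then
  \begin{equation}\label{even}
    \begin{gathered}
      \phi_\rho=O(\rho^n),\qquad \beta_\rho=a-D\phi+O(\rho^{n+1}),\qquad
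      \tau_\rho=-D\beta+O(\rho^{n+2}),\\
      D\tau=L^2Q\beta+b+O(\rho^{n+3}),\qquad \B\beta=b_\rho/L^2+O(\rho^{n+2}),
    \end{gathered}
  \end{equation}
  \begin{equation}\label{odd}
    \begin{gathered}
      \chi_\rho=\tilde a+O(\rho^n),\qquad \xi_\rho=-D\chi+O(\rho^{n+1}),\\
      D\xi=L^2Q\chi+\tilde b+O(\rho^{n+2}),\qquad
      \B\chi=\tilde b_\rho/L^2+O(\rho^{n+1}).
    \end{gathered}
  \end{equation}
\end{lemma}
\begin{proof}
  Differentiating \eqref{F} and eliminating $v^2$, we get
  \begin{align*}
    F'\equiv{}&E^2v\phi_\rho+E^2(D\phi+\beta_\rho)+v(D\beta+\tau_\rho)+D\tau-L^2Q\beta\\
    &+E\big(E^2\chi_\rho+v(D\chi+\xi_\rho)+D\xi-L^2Q\chi\big).
  \end{align*}
  Modulo $H_m$, an expression of degree at most one in $v$ is unique, so we can compare
  coefficients. The equations involving $\B$ follow by differentiating those for
  $D\tau$ and $D\xi$ with respect to $\rho$.
\end{proof}

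\subsection{Approximate conformal Killing tensors}\label{2.5}
We first list the possible leading parts of solutions, and then show that the mass rules
out most of them. We identify a quadratic form $q$ on $\R^3$ with a symmetric matrix and
with the polynomial $q(L)$.

\begin{lemma}\label{lem-flat}
  Suppose that $F\in\A^d$ and that $\{F,H\}\in\A^{d-2}$ modulo $H$. Then the part $F_d$
  of degree $d$ vanishes unless $d\in\{0,1,2\}$. For $d=2$, it has the form $q(L)$. For
  $d=1$, it only has components of parities $(-,+)$ and $(+,-)$. For $d=0$, it only has
  components of parities $(+,+)$ and $(-,-)$.
\end{lemma}
\begin{proof}
  The coefficients of $F_d$ satisfy \eqref{even} and \eqref{odd} with $m=0$, without
  sources or errors. By homogeneity, $\phi=\chi=0$ unless $d=0$. Next, $\beta=\xi=0$
  unless $d\in\{0,1\}$, and then $\tau=0$ unless $d\in\{0,1,2\}$.

  For $d=2$, we get $D\tau=0$. So $\tau$ is a Killing tensor of the round sphere and
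  hence a quadratic form in $L$. For $d=1$, we get $D\xi=0$, $(\kk^2-1)\beta=0$ and
  $\tau=-\rho D\beta$. For $d=0$, we get $(\kk^2-4)D\phi=0$ and $(\kk^2-1)\chi=0$, and
  the other coefficients are multiples of $D\phi$, $D^2\phi$ and $D\chi$. The claims on
  parities follow, since the inversion acts by $(-1)^k$.
\end{proof}

\begin{prop}\label{prop-size}
  (1) If $F\in\A^1$ and $F'\in\A^{-1}$ modulo $H_m$, then
  $F=E\,c\cdot L+c_0E^2+\A^{-2}$ for some $c\in\R^3$ and $c_0\in\R$.

  (2) If $F\in\A^0$ and $\{F,H\}\in\A^{-n}$ modulo $H$ for some $n\geq3$, then
  $F=c_0E^2+\A^{1-n}$. In particular, a conformal Killing tensor in $\A^0$ is a constant
  multiple of $E^2$.
\end{prop}
\begin{proof}
  (1) By \eqref{even} with $n=1$, we have $\phi=\phi_0+O(\rho^2)$ and
  $\beta=\beta_0-\rho D\phi_0+O(\rho^3)$, with $\phi_0,\beta_0$ independent of $\rho$,
  and $\B\beta=O(\rho^3)$. By \eqref{B}, the coefficient of $\rho^2$ in $\B\beta$ is
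  $-15mD\phi_0$. So $\phi_0$ is constant, and the coefficient of $\rho$ then gives
  $6m\beta_0=0$. Since $\tau=O(\rho)$, we conclude that $\tau=O(\rho^4)$.

  Likewise, \eqref{odd} gives $\chi=\chi_0+O(\rho^2)$ and $\B\chi=O(\rho^2)$, so
  $6m\chi_0=0$. Hence $\xi=\xi_0+O(\rho^3)$ with $D\xi_0=0$, which means that
  $\xi_0=c\cdot L$.

  (2) By \eqref{error}, part (1) applies, and $c=0$. Subtracting $c_0E^2$, which commutes
  with $H$, we can remove all parts of degree greater than $1-n$ by Lemma
  \ref{lem-flat}. The last claim follows from Proposition \ref{prop-ext}.
\end{proof}

\section{Rigidity of the Kerr metric}\label{3}
We now study the restrictions that a conformal Killing tensor imposes on the multipole
moments. The spin and the quadrupole require the interaction with the mass, while the
higher moments can be handled at leading order.

\subsection{A lemma on spherical harmonics}\label{3.1}
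For $e\in\R^3$ and a function $Z$ on $S^2$, put
$Z_e=\{Z,e\cdot L\}=e\cdot(\om\times\nabla Z)$. So $Z_e=0$ means that $Z$ is invariant
under rotations about $e$. By equivariance, $\{W_Z,e\cdot L\}=W_{Z_e}$.

\begin{lemma}\label{lem-alg}
  Let $Z\in\Ha_\ell$ with $\ell\geq2$. Suppose that $\{Z,q\}=0$, or that $\{W_Z,q\}$ is
  the product of $L^2$ with a function on $S^2$. Then $Z_e=0$ for all $e$ in the image of
  $q$. In particular, $Z=0$ if $q$ has rank at least two.
\end{lemma}
\begin{proof}
  We have to show that $\mathbf Z:=q(\om\times\nabla Z)$ vanishes. This is a map
  $S^2\to\R^3$ with components in $\Ha_\ell$. Over a point $\om$, the vector $L$ runs
  through $T_\om S^2$, and
  \[
    \{Z,q\}=2L\cdot\mathbf Z,\qquad \{W_Z,q\}=2L\cdot d\mathbf Z(L).
  \]
  Under either assumption, the tangential part of $\mathbf Z$ is thus a conformal Killing
  field of $S^2$. Hence $\mathbf Z=c_1\times\om+c_2+\psi\om$ for constant vectors
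  $c_1,c_2$ and a function $\psi$. For $\lambda=\ell(\ell+1)$, the tangential part of
  $\Delta\mathbf Z+\lambda\mathbf Z=0$ reads
  \[
    (\lambda-2)c_1\times\om+\nabla(\lambda\,c_2\cdot\om+2\psi)=0.
  \]
  So $c_1=0$ and $\psi+\frac\lambda2c_2\cdot\om$ is constant. The constant is zero, since
  $\mathbf Z$ has no component in $\Ha_1$. At a critical point $\om$ of $Z$, we have
  $\mathbf Z=0$ and hence $c_2=\frac\lambda2(c_2\cdot\om)\om$. As $\lambda\neq2$, this
  forces $c_2=0$. For the last claim, rotations about two different axes generate
  $SO(3)$.
\end{proof}

\subsection{Spin and quadrupole}\label{3.2}
The next result is the central step of the proof. Recall the data $J$, $Y$ and $Z$ from
Lemma \ref{lem-normal}.

\begin{prop}\label{prop-low}
  Any stationary conformal Killing tensor has the form
  \begin{equation}\label{K}
    K=q(L)+E\,c\cdot L+\A^0,
  \end{equation}
  where $\{J\cdot L,q\}=0$ and $c\times J=0$. Moreover, $Y_e=Z_e=0$ for all $e$ in the
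  image of $q$.
\end{prop}
\begin{proof}
  By Proposition \ref{prop-ext} and Lemma \ref{lem-flat}, we have $K=q(L)+F$ with
  $F\in\A^1$, and $\{F,H\}=\{H,q\}$ modulo $H$. For $S=\{J\cdot L,q\}$, we get
  $F'\equiv2\rho ES+\A^0$ from \eqref{error}. Then \eqref{odd} gives
  $\chi=\chi_0+O(\rho)$ and
  \[
    -(D^2+L^2)\chi_0=2S.
  \]
  The left hand side is the Codazzi tensor $-(\nabla^2\chi_0+\chi_0g_{S^2})$, and the
  right hand side is a Killing tensor of $S^2$. Hence both are parallel, so $S$ is a
  constant multiple of $L^2$. As a quadratic form in $L$, $S$ is trace-free, so $S=0$.

  It follows that the Kerr metric has a Killing tensor $K^J=q(L)+\A^0$. For $J=0$, we take
  $q(L)$ itself. For $J\neq0$, the form $q$ is a combination of $L^2$ and
  $(J\cdot L)^2$, and we use the Carter constant. Now redefine $F$ to be $K-K^J\in\A^1$.
  Modulo $H$, we have
  \begin{equation}\label{compare}
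    \{F,H\}=\{\delta,K^J\}=\{\delta,q\}+\A^{-4}.
  \end{equation}
  The right hand side lies in $\A^{-2}$, and its part of degree $-2$ only has parities
  $(+,+)$ and $(-,-)$. By Lemma \ref{lem-flat}, the same holds for the error $\Er$ in
  \eqref{error}. So Proposition \ref{prop-size}(1) applies to $F^{+-}$ and to $F^{-+}$,
  and we obtain \eqref{K}.

  Next, we subtract $E\,c\cdot L$ from $F$. Then $F\in\A^0$, and $\{H,E\,c\cdot L\}$,
  which lies in $\A^{-2}$, is added to the right hand side of \eqref{compare}. The error
  $\Er$ now lies in $\A^{-3}$, and by Lemma \ref{lem-flat} its part of degree $-3$ has no
  component of parity $(+,+)$. Put $X=\{Y,q\}$ and $X_1=2\{J\cdot L,c\cdot L\}$. Using
  Lemma \ref{lem-normal}, we get
  \[
    (F^{++})'\equiv E^2\big((2\rho+10m\rho^2)X+(\rho+2m\rho^2)X_1\big)
    -\tfrac12m\rho^4L^2X+\A^{-2}.
  \]
  Since $\beta=O(\rho)$, equation \eqref{even} with $n=2$ gives $\phi=\phi_0+O(\rho^3)$
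  and
  \begin{gather*}
    \beta=-\rho D\phi_0+\rho^2(X+\tfrac12X_1)+m\rho^3(\tfrac{10}3X+\tfrac23X_1)
    +O(\rho^4),\\
    \B\beta=-2m\rho^3X+O(\rho^4).
  \end{gather*}
  By \eqref{B}, the coefficients of $\rho^2$ and $\rho^3$ in the last equation give
  \begin{gather}
    (\kk^2-9)(X+\tfrac12X_1)=15mD\phi_0,\label{ob1}\\
    28(X+\tfrac12X_1)+(\kk^2-16)(\tfrac{10}3X+\tfrac23X_1)+2X=0.\label{ob2}
  \end{gather}
  In the second one, we have divided by $m$. Now $X$ has modes $0$ and $\pm2$, and $X_1$
  has mode $0$. On the modes $\pm2$, equation \eqref{ob2} reads $-10X=0$. On the mode
  $0$, which is absent from $D\phi_0$, equation \eqref{ob1} gives $X_1=-2X$, and then
  \eqref{ob2} reads $-30X=0$. Thus $X=0$ and $X_1=0$, and the latter means that
  $c\times J=0$.

  Finally, the component of parity $(-,-)$ of the same equation is
  \[
    (F^{--})'\equiv\rho^2E\{W_Z,q\}+\A^{-1}.
  \]
  By \eqref{odd}, we have $\chi=\chi_0+O(\rho^2)$, and the coefficient of $\rho$ in
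  $\B\chi$ gives $\{W_Z,q\}=3m\chi_0L^2$. The last claim now follows from Lemma
  \ref{lem-alg}.
\end{proof}

\begin{remark}
  Equation \eqref{ob1} is the condition arising in linearized gravity. For $q=L^2$ and
  $c=0$ it can be solved for any $Y$, which corresponds to the free quadrupole moment in
  Euler's problem. One can check \eqref{ob2} against the Kerr metric itself. In the
  gauge of \cite{HT}, its quadrupole term of second order in $J$ leads to a multiple of
  $a=2\rho X$ and $b=7m\rho^4L^2X$. For these, both sides of the equation for $\B\beta$
  have the coefficient $28mX$ at $\rho^3$, so there is no obstruction.
\end{remark}

\subsection{Higher multipoles}\label{3.3}
To treat all remaining orders at once, we compare $H$ with a model that has a Killing
tensor with the same leading terms as $K$.

\begin{lemma}\label{lem-high}
  Let $K$ be a conformal Killing tensor of the form \eqref{K}. Let $\hat H$ and $\hat K$
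  be stationary quadratic polynomials such that $\{\hat K,\hat H\}=0$ and $\hat K$ has the
  form \eqref{K} with the same $q$ and $c$. Suppose that
  $\delta:=H-\hat H=h_{Y,Z}+\A^{-\ell-2}$ for some $Y,Z\in\Ha_\ell$.

  (1) If $\ell\geq3$, then $Y_e=Z_e=0$ for all $e$ in the image of $q$.

  (2) Suppose that $\ell\geq2$, that $\hat K=\pm(e\cdot L)^2+E\,c\cdot L$, where $e=0$
  is allowed, and that $Y_e=Z_e=0$. Then $Y_c=Z_c=0$.
\end{lemma}
\begin{proof}
  For $F=K-\hat K\in\A^0$, we have $\{F,H\}=\{\delta,\hat K\}$ modulo $H$.

  (1) The right hand side is $\{h_{Y,Z},q\}+\A^{-\ell-1}$. By Proposition
  \ref{prop-size}(2), subtracting a multiple of $E^2$ gives $F\in\A^{1-\ell}$. Then
  \[
    F'\equiv2\rho^{\ell-1}E^2\{Y,q\}+\rho^\ell E\{W_Z,q\}+\A^{1-\ell}.
  \]
  Lemma \ref{lem-transport} first gives $\phi,\chi=O(\rho^\ell)$. The equation for
  $\B\chi$ then shows that $\{W_Z,q\}=0$. Further,
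  $\beta=\frac2\ell\rho^\ell\{Y,q\}+O(\rho^{\ell+1})$, and the equation for $\B\beta$
  gives $(\kk^2-(\ell+1)^2)\{Y,q\}=0$. Since only modes $|k|\leq\ell$ occur, we get
  $\{Y,q\}=0$, and Lemma \ref{lem-alg} applies.

  (2) By assumption, $\{\delta,e\cdot L\}\in\A^{-\ell-2}$. Hence
  \[
    \{\delta,\hat K\}=\pm2(e\cdot L)\{\delta,e\cdot L\}+E\{\delta,c\cdot L\}
    \in\A^{-\ell-1},
  \]
  and we may assume that $F\in\A^{-\ell}$. The set $\{e\cdot L=0\}\subset T^*S^2$ is
  invariant under the flow of $D$, so Lemma \ref{lem-transport} remains valid after
  restriction to it. There we have
  \[
    F'\equiv2\rho^{\ell-1}E^3Y_c+\rho^\ell E^2W_{Z_c}+\A^{-\ell}.
  \]
  Thus $\phi=O(\rho^{\ell+1})$, and the leading terms of $\chi$ and $\beta$ are
  $\frac2\ell\rho^\ell Y_c$ and $\frac1{\ell+1}\rho^{\ell+1}W_{Z_c}$. The equations
  involving $\B$ give
  \[
    (\kk^2-(\ell+1)^2)Y_c=0,\qquad(\kk^2-(\ell+2)^2)W_{Z_c}=0 .
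  \]
  Again only modes $|k|\leq\ell$ occur, so $Y_c$ and $W_{Z_c}$ vanish wherever
  $e\cdot L=0$. This set covers $S^2$, so $Y_c=0$. If $e=0$, we also get $Z_c=0$. If
  $e\neq0$, inserting $L=e\times\om$ gives $(Z_c)_e=0$. Together with $Z_e=0$, this
  implies $Z_{e\times c}=0$. So either $c$ is a multiple of $e$ or $Z=0$, and $Z_c=0$ in
  both cases.
\end{proof}

\subsection{Stationary conformal Killing tensors}\label{3.4}
We can now read off the geometry from the leading term of $K$.

\begin{thm}\label{thm-stat}
  Let $K$ be a stationary conformal Killing tensor, written as in \eqref{K}.

  (1) If $q$ has rank at least two, then $g$ is isometric near infinity to the Kerr
  metric with parameters $m$ and $J$.

  (2) If $q$ has rank at most one, then $K$ is reducible near infinity.
\end{thm}
\begin{proof}
  (1) By Proposition \ref{prop-low}, $H-H^J\in\A^{-4}$. Since $c\times J=0$, the
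  polynomial $\hat K=K^J+E\,c\cdot L$ is a Killing tensor for $\hat H=H^J$. Suppose that
  $H-H^J\in\A^{-\ell-1}$ for some $\ell\geq3$. By Lemma \ref{lem-mult}, a change of
  coordinates of degree $-\ell$ turns its leading part into a multipole, and this
  preserves \eqref{K}. The multipole vanishes by Lemma \ref{lem-high}(1), so
  $H-H^J\in\A^{-\ell-2}$.

  The degrees of these coordinate changes tend to $-\infty$. By Borel's lemma, there is
  a single change, smooth in $(\rho,\om)$, after which $H-H^J$ vanishes to infinite
  order. The claim follows from the uniqueness result recalled in Section \ref{2.1}.

  (2) Write $q=\pm(e\cdot L)^2$, and let $G\subset SO(3)$ be the group generated by the
  rotations about those of the vectors $e$ and $c$ which are non-zero. We claim that, for
  each $\ell\geq2$, there are coordinates in which $H$ is $G$-invariant modulo
  $\A^{-\ell-1}$. By Proposition \ref{prop-low}, we have $e\times J=c\times J=0$. So
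  $H^J$ is $G$-invariant, which proves the claim for $\ell=2$.

  Assume the claim for $\ell$, and let $\hat H$ be the average of $H$ over $G$. Then
  $\hat K=q(L)+E\,c\cdot L$ commutes with $\hat H$. The vacuum equation prescribes the
  flat linearized Ricci tensor of the part of degree $-\ell-1$ of $H$ in terms of the
  parts of higher degree, which are $G$-invariant. So the leading part of $H-\hat H$
  solves the flat linearized equation, and it has zero average. By Lemma \ref{lem-mult}
  and a change of coordinates, we may assume that it is $h_{Y,Z}$, where $Y$ and $Z$ have
  zero average. For $\ell=2$ no change is needed, and $Y_e=Z_e=0$ holds by Proposition
  \ref{prop-low}, since we have only subtracted averages from the harmonics occurring
  there. For $\ell\geq3$, it holds by Lemma \ref{lem-high}(1). Lemma \ref{lem-high}(2)
  then gives $Y_c=Z_c=0$. So $Y$ and $Z$ are $G$-invariant and hence zero, which proves
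  the claim for $\ell+1$.

  By Borel's lemma again, there are coordinates in which $e\cdot L$ and $c\cdot L$
  commute with $H$ to infinite order. Transforming back to the original analytic
  coordinates and using Proposition \ref{prop-ext}(2), we obtain Killing fields $\zeta_e$
  and $\zeta_c$ with the same expansions as these two fields. Then
  $K\mp\zeta_e^2-E\zeta_c$ is a conformal Killing tensor in $\A^0$. By Proposition
  \ref{prop-size}(2), it is a constant multiple of $E^2$.
\end{proof}

\subsection{Time dependence}\label{3.5}
It remains to remove the assumption that $K$ is stationary. The obstruction here is the
logarithmic time delay of light rays.

\begin{prop}\label{prop-time}
  Any conformal Killing tensor of valence two on a stationary vacuum end of non-zero mass
  is stationary.
\end{prop}
\begin{proof}
  The operator $\partial_t$ acts on trace-free conformal Killing tensors and maps $\A^d$
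  to $\A^{d-1}$. By Proposition \ref{prop-ext}, it is nilpotent. So it suffices to show
  that $K=\partial_t\tilde K$ vanishes if it is stationary. In this case,
  $\tilde K=tK+F$ with $F\in\A^4$ stationary. Modulo $H$, we have
  \[
    \{F,H\}=-K\{t,H\},\qquad\text{where}\quad\{t,H\}=E/f+\A^{-2}.
  \]
  Write $K$ as in \eqref{K}. Lemma \ref{lem-flat} shows that $F\in\A^3$, so
  $F'\equiv-\rho^{-2}Eq+\A^3$. By \eqref{odd}, we get $\chi=O(\rho^{-2})$ and
  $\B\chi=2\rho^{-3}q/L^2+O(\rho^{-2})$. Hence $q=0$.

  Since $c\times J=0$, we have $\{E\,c\cdot L,H\}\in\A^{-3}$. So
  $K=E\,c\cdot L+c_0E^2+\A^{-2}$ by Proposition \ref{prop-size}(2). Now Lemma
  \ref{lem-flat} gives $F\in\A^2$, and
  \[
    F'\equiv-\rho^{-2}f^{-1}(E^2\,c\cdot L+c_0E^3)+\A^1 .
  \]
  By \eqref{even}, we get $\phi=O(1)$ and
  \[
    \beta=(\rho^{-1}-2m\log\rho)\,c\cdot L+\beta_0+O(\rho),\qquad \B\beta=O(\rho),
  \]
  with $\beta_0$ independent of $\rho$. The coefficient of $\rho^0\log\rho$ in $\B\beta$
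  is $2m\,c\cdot L$, so $c=0$.

  Lemma \ref{lem-flat} now shows that the part of degree two of $F$ is some $q_1(L)$.
  Subtracting it, we get $F\in\A^1$ and
  \[
    F'\equiv-c_0\rho^{-2}f^{-1}E^3+2\rho E\{J\cdot L,q_1\}+\A^0 .
  \]
  By \eqref{odd}, we have $\chi=c_0(\rho^{-1}-2m\log\rho)+\chi_0+O(\rho)$, and $\B\chi$
  has no term $\rho^0\log\rho$. As before, this gives $c_0=0$. So $K\in\A^{-2}$, and
  $K=0$ by Proposition \ref{prop-ext}.
\end{proof}

\begin{proof}[Proof of the theorem in the introduction]
  By Proposition \ref{prop-time}, all conformal Killing tensors are stationary. They form
  a finite dimensional space, so Theorem \ref{thm-stat} shows that either all of them are
  reducible on one neighborhood of infinity, or $g$ is a Kerr metric near infinity.

  In the second case, we apply Proposition \ref{prop-low} to $H=H^J$ and subtract the
  Killing tensor $K^J+E\,c\cdot L$ from $K$. By Proposition \ref{prop-size}(2), a constant
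  multiple of $E^2$ remains. So $K$ is reducible if $J=0$, and reducible up to a multiple
  of the Carter tensor if $J\neq0$.

  Finally, if $K$ is a Killing tensor, then so is the summand $\lambda H$ in this
  decomposition. Hence $\{\lambda,H\}=0$, and $\lambda$ is constant.
\end{proof}

\end{document}
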